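# CONTACT MAPPING CLASSES SUPPORTED NEAR A LEGENDRIAN SPHERE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. In infinitely many dimensions, we construct a contactomorphism that is supported in an arbitrarily small neighborhood of a Legendrian sphere and is formally isotopic to the identity. We place it along one fiber of the unit cotangent bundle of any closed stably parallelizable manifold with infinite fundamental group. There it is not contact isotopic to the identity, and it is not even symplectically pseudo-isotopic to the lift of a diffeomorphism of the base. The obstruction comes from Waldhausen's algebraic $K$-theory of a point.

## 1. INTRODUCTION

In [MN16], Massot and Niederkrüger found contactomorphisms, in every odd dimension at least three, that are smoothly isotopic to the identity without being symplectically pseudo-isotopic to it. Their examples are global rotations of specially built manifolds. Symplectic topology, by contrast, has a local source of mapping classes, since every Lagrangian sphere carries a Dehn twist. The purpose of this paper is to show that Legendrian spheres carry non-trivial contact mapping classes, and that these classes survive in unit cotangent bundles.

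Unit cotangent bundles of surfaces give no hint of this. By work of Giroux and Massot [GM17], the contact mapping classes of the manifold of contact elements of a closed orientable surface of higher genus all come from diffeomorphisms of the surface.

Let $S^*Q$ denote the unit cotangent bundle of a manifold $Q$. The manifold $S^*\mathbb R^n\cong J^1S^{n-1}$ is the model neighborhood of a Legendrian sphere, so a compactly supported contactomorphism $\psi$ of $S^*\mathbb R^n$ can be implanted along any such sphere. In particular, a chart $\mathbb R^n\subset Q$ turns $\psi$ into a contactomorphism $\psi_Q$ of $S^*Q$ supported near one fiber.

We call $\psi$ **formally trivial** if it is the end of a smooth isotopy $\psi_t$ such that the loop $\psi_t^*\xi$ is contractible among almost contact structures, everything having compact support. Following [CE12, MN16], a **symplectic pseudo-isotopy** is a symplectomorphism of the symplectization that is the identity near the negative end and the homogeneous lift of a contactomorphism near the positive end. Two contactomorphisms are symplectically pseudo-isotopic if they differ by a contactomorphism arising in this way. Contact isotopic maps are symplectically pseudo-isotopic [MN16, Observation 2.1].

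**Theorem 1.1.** *Let $n=4j+3$, where $j$ is a positive multiple of $9$. There is a compactly supported, formally trivial contactomorphism $\psi$ of $S^*\mathbb R^n$ with the following property. For every closed connected stably parallelizable $n$-manifold $Q$ with infinite fundamental group, $\psi_Q$ is not symplectically pseudo-isotopic to the identity, nor to the lift of any diffeomorphism of $Q$.*

*If $3^\nu$ is the largest power of $3$ dividing $j$, the same holds for $\psi_Q^l$ whenever $l>0$ is not divisible by $3^{\nu-1}$.*

The theorem applies to the torus $\mathbb T^n$. It also applies to a finite cover of every closed hyperbolic $n$-manifold, since these manifolds are virtually stably parallelizable [Sul79].

Other high-dimensional contact mapping classes were constructed in [LZ18, CKS18, Gir21], and Cieliebak and Eliashberg obtained examples from smooth pseudo-isotopies [CE12, Section 14.5]. To our knowledge, no formally trivial class supported near a Legendrian sphere was known to be non-trivial. Two of the usual tests cannot detect $\psi_Q$. Its support can be shrunk onto a fiber, so by general position it preserves the isotopy class of every closed Legendrian. For the same reason it fixes most of any given pre-Lagrangian, so the non-displaceability theorem of [MN16] does not apply.

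We use instead generating functions on Waldhausen's tubes [Wal82, Kra18, ACGK25, AIS26]. The idea of building Legendrians from families of $h$-cobordisms goes back to Eliashberg and Gromov [EG98], and Eliashberg and Kragh have announced related families of Legendrian unknots. The closest precedent is the counterexample to the nearby Lagrangian conjecture in $T^*(S^9\times S^{N-1})$ given in [OAI26]. From it we take two ideas: coupling a family to the linear functions indexed by a sphere, and deriving a contradiction from a generating function with one critical point per fiber. Here the sphere is only immersed, with a twisted framing, so that the whole construction fits over a ball.

**Outline.** Section 2 turns a loop of Legendrian planes into a contactomorphism of $S^*\mathbb R^n$ and extends it to $T^*\mathbb R^n$. Section 3 gives an obstruction to being the image of the zero section under a compactly supported symplectomorphism. Section 4 constructs the loop, and Section 5 proves Theorem 1.1. The only computation in stable homotopy theory is in the appendix.

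**About the limits of the method.** The main question in the subject is whether a contactomorphism supported in a Darboux ball can be non-trivial there, or equivalently whether the contactomorphism group of the standard sphere can be disconnected. We do not answer it. Our map $\psi$ becomes contact isotopic to the identity under a suitable embedding of $S^*\mathbb R^n$ into standard contact space. We also do not know whether $\psi_Q$ is non-trivial when $Q$ is simply connected, or whether it has infinite order.

## 2. From loops of Legendrians to contactomorphisms

We equip jet spaces with the contact form $\alpha=p\,dq-dz$. We set $k=n-1$ and denote by $Z$ the zero section of $J^1\mathbb R^k$.

Let $\Lambda_b\subset J^1M$, $b\in B$, be a smooth family of embedded Legendrians. Parametrize it locally and add the momentum $\partial_bz-p\,\partial_bq$. This gives an embedded Legendrian in $J^1(M\times B)$, independent of the parametrization, which we call the **trace** of the family.

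**Definition.** A compactly supported contact isotopy $(\varphi_t)_{t\in[0,1]}$ of $J^1\mathbb R^k$, starting at the identity and stationary near $t=0,1$, is **admissible** if $\varphi_1$ is the identity near $Z$. Its **trace** is the trace of $\Lambda_t=\varphi_t(Z)$, where $\Lambda_t=Z$ for $t\notin[0,1]$.

The trace is a Legendrian in $J^1\mathbb R^n$ that agrees with the zero section outside a compact set. Admissible isotopies can be iterated. The $l$-th iterate ends at $\varphi_1^l$, and its trace is made of $l$ copies of the original one placed side by side.

**Proposition 2.1.** *There is a contactomorphism $h\colon J^1\mathbb R^k\setminus Z\to S^*\mathbb R^n$ such that, for every admissible isotopy, some symplectomorphism $\Psi$ of $T^*\mathbb R^n$ has the following properties.*

1. *It is the identity over the complement of a compact subset of $\mathbb R^n$.*
2. *Far from the zero section it is the homogeneous lift of $h\varphi_1h^{-1}$.*
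3. *The image of the zero section has a Legendrian lift that is Legendrian isotopic, with compact support, to the trace of the isotopy.*

*Proof.* Write $u=(q,s)$ for the coordinates of $\mathbb R^k\times\mathbb R$ and $\eta=(P,\sigma)$ for the momenta. Setting $P=e^sp$ and $\sigma=e^sz$ identifies the symplectization of $J^1\mathbb R^k$ with $T^*\mathbb R^n$, because $e^s\alpha=\lambda-d\sigma$ for the canonical form $\lambda$. The cylinder over $Z$ becomes the zero section, and the $\mathbb R$-action becomes
$$\mu_r(u,\eta)=(u+re_n,\,e^r\eta).$$
For $\eta\ne0$, set $H_0(\eta)=\sigma\log|\eta|$ and consider the symplectomorphism
$$\Theta_0(u,\eta)=(u-\nabla H_0(\eta),\,\eta).$$
Since $\nabla H_0(e^r\eta)=\nabla H_0(\eta)+re_n$, it conjugates $\mu_r$ to fiberwise multiplication by $e^r$. It therefore induces a contactomorphism $h$ between the orbit spaces.

Multiply the homogeneous Hamiltonian of $\varphi_t$ by a function of $s$ that vanishes for $s\le0$ and equals $1$ for $s\geq1$. Let $\Phi_t$ be the resulting flow. It is the homogeneous lift of $\varphi_t$ for large $s$, and hence for large $|\eta|$. For some $s_1$, the Lagrangian $L_t=\Phi_t(\mathbb R^n)$ is the cylinder over $\Lambda_t$ on $\{s\ge s_1\}$. In particular $L_1$ agrees with the zero section outside a compact set, so it lies in $\{|\eta|<R\}$ for some $R$.

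Let $H(\eta)$ vanish for $|\eta|\le R$ and equal $H_0$ for large $|\eta|$. Define $\Theta$ by the formula above with $H$ in place of $H_0$, and set $\Psi=\Theta\Phi_1\Theta^{-1}$. Property (2) is immediate, and $\Psi(\mathbb R^n)=L_1$. Because the isotopy is admissible, the support of $\Phi_1$ lies in the union of a compact set and the forward $\mu$-orbit of a compact subset of $\{\eta\ne0\}$. The image of this union under $\Theta$ has bounded projection to $\mathbb R^n$, which gives (1).

For (3), let $e^s\Lambda$ denote the image of $\Lambda$ under multiplication of $(p,z)$ by $e^s$. Lift the plane $L_t$ to $J^1\mathbb R^n$ so that $z=0$ for large $|q|$. On $\{s\geq s_1\}$ this lift is the trace of $s\mapsto e^s\Lambda_t$. Replace that part by the trace of
$$s\longmapsto e^s\Lambda_{t+(1-t)\beta(s)},$$
where $\beta$ increases from $0$ to $1$ on $[s_1+1,s_1+2]$. As $t$ varies we obtain a compactly supported Legendrian isotopy. At $t=1$ it gives the lift of $L_1$, and at $t=0$ it gives the trace of $s\mapsto e^s\Lambda_{\beta(s)}$. It remains to deform the factor $e^s$ to $1$ and to reparametrize $s$. □

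The derivative $(y,t)\mapsto D\varphi_t(y)$ of an admissible isotopy along $Z\times[0,1]$ is the identity near the boundary and at infinity. It defines a **derivative class** in $\pi_nO(2n-1)$.

**Lemma 2.2.** *Let $n\ge7$ and $n\equiv3\pmod 4$. If the derivative class of an admissible isotopy vanishes, then $\varphi_1^{2^r}$ is formally trivial on $Y=J^1\mathbb R^k\setminus Z$ for some $r$.*

*Proof.* The space of embeddings $\mathbb R^k\to\mathbb R^{2k+1}$ that are standard at infinity is $(k-2)$-connected [Bud08]. Hence the loop of normally framed embeddings $\varphi_t|_Z$ comes from an element of $\pi_nO(n)$. This element stabilizes to the derivative class, so it comes from $\pi_{n+1}(O(2n-1)/O(n))$. Since $n$ is odd, that group is a finite $2$-group.

We may therefore pass to a $2^r$-th iterate and assume that the loop of framed embeddings is contractible. By isotopy extension, the path $\varphi_t$ is then homotopic in $\mathrm{Diff}_c(\mathbb R^{2n-1})$, relative to its endpoints, to an isotopy $\varphi'_t$ with compact support in $Y$.

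Trivialize the tangent bundle compatibly with $\xi$. Almost contact structures then become maps to $X=SO(2n-1)/U(n-1)$. Let $G$ be the fundamental group of the space of compactly supported maps from $Y\cong S^{n-1}\times\mathbb R^n$ to $X$. There is an exact sequence
$$\pi_{2n}X\longrightarrow G\longrightarrow\pi_{n+1}X,$$
whose last group has order at most $2$ by Bott periodicity. Extension from $Y$ to $\mathbb R^{2n-1}$ is a left inverse of the first arrow. It kills the class $g$ of the loop $\varphi_t'^*\xi$, because $\varphi'_t$ is homotopic to a contact isotopy of $\mathbb R^{2n-1}$. Thus $2g=0$. Finally, $2g$ is the class attached to the isotopy $\varphi'_t$ followed by $\varphi_1\varphi'_t$, which ends at $\varphi_1^2$. □

## 3. From compactly supported symplectomorphisms to rigid tubes

We first recall Waldhausen's spaces; see [Wal82] and [AIS26, Section 3]. A **bump** in $\mathbb R^N$ is the image of the half-space $\{w_N\le0\}$ under a compactly supported isotopy. The space of bumps is a model for the space of $h$-cobordisms on a disk. A **tube** is defined in the same way, starting from the half-space with one trivial handle attached. We allow a handle of index zero, that is, a disjoint ball.

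Both kinds of domains can be stabilized. One replaces $\{g(w)\le0\}$ by $\{g(w)+|w'|^2-|w''|^2\le0\}$ and straightens the result at infinity. The stable spaces of bumps and of tubes are denoted by $\mathcal H$ and $\mathcal T$.

Inserting a bump at a boundary point of a fixed tube defines a map $i\colon\mathcal H\to\mathcal T$. The choice of point is irrelevant, because stabilized tubes have connected boundary. Attaching round handles along linear subspaces defines the rigid tube map $BO\to\mathcal T$. A bundle of tubes is **rigid** if its classifying map to $\mathcal T$ factors through $BO$ up to homotopy.

Let $\mathrm{Wh}$ be the cofiber of the unit map $\mathbb S\to A(*)$.

**Theorem 3.1.**

1. ([Wal82], [WJR13]; see also [BDW09].) *Placing bumps side by side makes $\mathcal H$ an infinite loop space, equivalent as such to $\Omega^{\infty+1}\mathrm{Wh}$.*
2. ([Igu88].) *For $m\ge16$, every class in $\pi_4\mathcal H$ is represented by bumps in $\mathbb R^{m+1}$.*
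3. ([Wal82].) *There is a fibration sequence $\mathcal H\xrightarrow{i}\mathcal T\to BG$, and the rigid tube map lifts the usual map $BO\to BG$. Hence the homotopy pullback of $\mathcal H\to\mathcal T\leftarrow BO$ is $G/O$.*
4. ([Rog94].) *The resulting Hatcher–Waldhausen map $hw\colon G/O\to\mathcal H$ is an infinite loop map for a second, multiplicative, infinite loop structure on $\mathcal H$.*

For $x\in\pi_*\mathcal H$ and $\theta\in\pi_*^s$, the product $x\cdot\theta$ always refers to the structure in (1). Our examples exploit the difference between the structures in (1) and (4).

A **generating function** on a tube bundle $W\subset M\times\mathbb R^N$ is a function $F$ on the fiberwise interior of $W$ with three properties. It tends to $+\infty$ at the boundary. It equals $-\log(-w_N)$ outside a fiberwise bounded set. Its fiberwise critical set is transversally cut out and proper over $M$. It generates a Legendrian $\Lambda\subset J^1M$ if $(q,w)\mapsto(q,\partial_qF,F)$ is a diffeomorphism from that critical set onto $\Lambda$.

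**Theorem 3.2** (Chekanov, Eliashberg–Gromov [EG98, Theorem 4.1.1]; see [AIS26] for tubes). *Let $\Lambda_t\subset J^1M$ be a compactly supported Legendrian isotopy. If $\Lambda_0$ has a generating function on a tube bundle $W$, then $\Lambda_1$ has one on a stabilization of $W$.*

The next lemma is also known; compare [Kra18], [AIS26] and [OAI26, Proposition 3.1].

**Lemma 3.3.** *A tube bundle over a closed manifold is rigid if it carries a generating function with a single, non-degenerate, critical point in each fiber.*

*Proof.* Let $E$ be the bundle of negative eigenspaces at the critical points. The descending manifolds of a fiberwise gradient form a disk bundle $D(E)$, attached to a low sublevel set, which is a half-space. The gradient flow shrinks each tube, through tubes, to the union of this half-space and a thin handle around the disk. After adding enough positive squares, general position makes the family of disks isotopic to the round one given by a linear embedding of $E$. □

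We can now prove the obstruction. It applies to all compactly supported symplectomorphisms, whether or not they are isotopic to the identity.

**Theorem 3.4.** *Let $Q$ be a closed connected manifold of dimension at least $3$, with infinite fundamental group and zero Euler characteristic. Let $\phi$ be a compactly supported symplectomorphism of $T^*Q$, and let $\Gamma\subset J^1Q$ be Legendrian isotopic to a lift of $\phi(Q)$. Then every tube bundle carrying a generating function for $\Gamma$ is rigid.*

*Proof.* Since $H^1_c(T^*Q;\mathbb R)=0$, we have $\phi^*\lambda-\lambda=dS$ with $S$ compactly supported. Thus $(y,z)\mapsto(\phi(y),z+S(y))$ is a contactomorphism of $J^1Q$. By Theorem 3.2, we may assume that $\Gamma$ is the image of the zero section under it. Let $W$ be a tube bundle carrying a generating function for $\Gamma$.

Let $\tilde Q$ be the universal cover and $\pi$ its deck group. Lift the contactomorphism to a map $\tilde\phi$ of $J^1\tilde Q$ that is the identity for large $|p|$. This lift commutes with $\pi$, so it moves base points by less than some constant $C$.

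Consider the bundle
$$\hat Q=(\tilde Q\times\tilde Q)/\pi\longrightarrow Q$$
given by the first factor. We claim that some compactly supported function $f$ on $\hat Q$ has the following property: for every $q\in\tilde Q$, the function $f_q=f(q,\cdot)$ has no critical point within distance $C$ of $q$.

The manifold $\tilde Q$ is connected and non-compact. By Phillips' theorem [Phi67], the differential is a weak equivalence from the space of submersions $\tilde Q\to\mathbb R$ to the space of nowhere vanishing $1$-forms. This map is $\pi$-equivariant, so it induces a fiberwise weak equivalence between the two associated bundles over $Q$. The second bundle has a section, namely the lift of a nowhere vanishing $1$-form on $Q$. Hence so does the first. Smoothing this section and cutting it off outside the compact set $\{d\le C\}\subset\hat Q$ proves the claim.

For $r\geq0$, consider the Legendrians
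$$\Lambda_{q,r}=\tilde\phi\big(j^1(rf_q)\big)\subset J^1\tilde Q .$$
Their trace with respect to $q$ descends to a Legendrian $\hat\Gamma_r\subset J^1\hat Q$, and $r\mapsto\hat\Gamma_r$ is a compactly supported isotopy. The Legendrian $\hat\Gamma_0$ is the pullback of $\Gamma$ under the second projection $\mathrm{pr}_2\colon\hat Q\to Q$. By Theorem 3.2, each $\hat\Gamma_r$ has a generating function on a stabilization of $\mathrm{pr}_2^*W$.

For large $r$, the part of $j^1(rf_q)$ lying within distance $C$ of $q$ misses the support of $\tilde\phi$. No other part can be sent to the fiber over $q$. So $\hat\Gamma_r$ has exactly one point over each point of the diagonal $Q\subset\hat Q$, and it is a graph near that point. The restriction of $\mathrm{pr}_2^*W$ to the diagonal is $W$, which is therefore rigid by Lemma 3.3. □

## 4. From immersed spheres to loops of Legendrians

In this section $m\ge16$, $k=m+3$ and $n=m+4$. We write $J\colon\pi_mO\to\pi_m^s$ for the $J$-homomorphism.

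**Proposition 4.1.** *For all $x\in\pi_4\mathcal H$ and $\gamma\in\pi_mO$, there is an admissible isotopy of $J^1\mathbb R^k$ with the following properties.*

1. *Its derivative class vanishes.*
2. *Its trace has a generating function on a tube bundle, both constant outside a compact subset of $\mathbb R^n$, and this bundle represents $\pm i_*(x\cdot J\gamma)\in\pi_n\mathcal T$.*

**4.1. The model.** Let $B\subset\mathbb R^{m+1}$ be the closed unit ball, let $v_0\in S^m$, and let $D\subset\mathbb R^3$ be the open unit disk. By Theorem 3.1(2), we can represent $x$ by a smooth family of bumps indexed by $b=(y,t)\in D\times\mathbb R$ and trivial outside a compact subset of $D\times(0,1)$. Shrink these bumps and insert them into $\partial B$ at $-v_0$. We obtain domains $\Omega_b$ that agree with $B$ outside the $\varepsilon$-ball around $-v_0$, and whose boundaries move with speed $O(\varepsilon)$ as $b$ varies. The number $\varepsilon$ will be chosen last.

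Set $M=S^m\times D$. For $w\in\partial\Omega_{(y,t)}$, let $v$ be the inward unit normal at $w$. Consider the point of $J^1M$ over $(v,y)$ with
$$z=1+\langle v,w\rangle,\qquad p_v=w-\langle v,w\rangle v,\qquad p_y=\langle v,\partial_yw\rangle. \tag{4.1}$$
For fixed $t$ these points form a Legendrian $\Lambda'_t$. It is embedded, because $w=p_v+(z-1)v$.

If $w$ lies outside the bump, then $w=-v$ and the point (4.1) lies on the zero section. If $w$ is close to $-v_0$, then the point (4.1) is close to $j^1f$, where
$$f(v,y)=1-\langle v,v_0\rangle .$$
Fix $\delta>0$, and let
$$U=\{|z-f|<\delta,\ |p-df|<\delta\}\subset J^1M.$$
For small $\delta$, the zero section meets $U$ in a set $Z'$ that is the product of $D$ and a small cap around $v_0$. For small $\varepsilon$, the family $\Lambda'_t$ agrees with the zero section outside a compact subset of $U$. So there is a contact isotopy $\theta_t$ with compact support in $U$ such that $\theta_t(Z')=\Lambda'_t\cap U$. In particular $\theta_1(Z')=Z'$.

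**4.2. The loop.** Let $\iota_0\colon M\to\mathbb R^k$ be the standard tubular neighborhood of $S^m$. By the Smale–Hirsch theorem, there is an immersion $\iota_1\colon M\to\mathbb R^k$ that equals $\iota_0$ near $\{v_0\}\times D$ and whose derivative differs from that of $\iota_0$ by $\gamma\in\pi_mO(k)=\pi_mO$. The stable framings of $S^m$ given by $\iota_0$ and $\iota_1$ represent $0$ and $\pm J\gamma$. Each $\iota_a$, for $a=0,1$, induces a contact immersion $I_a\colon J^1M\to J^1\mathbb R^k$.

We can arrange that $I_1$ is injective on the part of $j^1f$ over $S^m\times\{0\}$. Indeed, a double point comes from points $v\ne v'$ with $f(v)=f(v')$. There is no such double point near $v_0$, where $\iota_1$ is an embedding. Elsewhere, $df$ is non-zero at both $v$ and $v'$. Equality of the base points and of the covectors then imposes $2k$ independent conditions on the $1$-jets of $\iota_1$ at these points. Since $2k>2m$, multijet transversality removes all double points.

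After shrinking and rescaling $D$, and choosing $\delta$ small, we thus have the following.

- Each $I_a$ is injective on $U$, and $I_a(U)\cap Z=I_a(Z')$.
- The maps $I_0$ and $I_1$ agree near $Z'$.
- There is $c_0>0$ such that distinct points $(v,y)$, $(v',y')$ with the same image under $\iota_a$ satisfy $|v-v'|\ge c_0$.

Extend $\theta^a_t=I_a\theta_tI_a^{-1}$ by the identity to $J^1\mathbb R^k$. The maps $\theta^0_1$ and $\theta^1_1$ preserve $Z$ and agree near it. After reparametrization, the following isotopy is therefore admissible:
$$\varphi_t=\begin{cases}\theta^1_t&\text{for }0\le t\le1,\\ \theta^0_{2-t}\,(\theta^0_1)^{-1}\,\theta^1_1&\text{for }1\le t\le2.\end{cases}$$
The Legendrian $\varphi_t(Z)$ runs through the loop $\theta^1_t(Z)$, and then backwards through the loop $\theta^0_t(Z)$.

*Proof of Proposition 4.1(1).* The map $g=DI_1\,(DI_0)^{-1}\colon U\to GL(2n-1)$ is the identity along $Z'$. At the image of a point $\zeta\in Z'$ we have
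$$D\theta^1_t=g(\theta_t\zeta)\,D\theta^0_t.$$
So the derivative class is the image under $g$ of the class of $(\zeta,t)\mapsto\theta_t\zeta$ in $\pi_n(U,Z')$. Since $Z'$ is contractible and $U\simeq S^m$, this group is $\pi_{m+4}(S^m)=0$. □

**4.3. The generating function.** We fix $a$ and write $\iota=\iota_a$. Over a point $(q,t)\in\mathbb R^n$ we will use a ball with one bump for each preimage of $q$ under $\iota$.

Choose $N\geq2m+4$. Let $\mathbb R^N$ contain $\mathbb R^{m+1}$, a second orthogonal copy of $\mathbb R^{m+1}$, and a unit vector $e$ orthogonal to both. For $v\in S^m$, let $\hat v$ be the corresponding vector of the second copy. Write $r_{v,v'}$ for the reflection exchanging two orthogonal unit vectors, and set
$$A(v)=r_{v_0,\hat v}\circ r_{v,e}\in SO(N).$$

**Observation 4.2.** *We have $A(v)v=e$. The map $v\mapsto A(v)v_0$ is injective, and $A$ is null-homotopic.*

*Proof.* The first assertion is clear. With $c=\langle v,v_0\rangle$, the vector $A(v)v_0$ has component $c$ along $e$ and component $(1-c^2)\hat v$ in the second copy. These determine $v$. Finally, each of the two reflections depends on $v$ through a map $S^m\to S^{N-1}$, which is null-homotopic. □

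Choose defining functions, with $\Omega_b=\{g_b\le0\}$, that equal $|w|^2-1$ outside the $\varepsilon$-ball around $-v_0$ and satisfy $|g_b|\le3\varepsilon$ inside it. We take $g_b=|w|^2-1$ for $b$ outside a compact subset of $D\times(0,1)$. The stabilized domains
$$\hat\Omega_b=\{g_b(w)+|w'|^2\le0\}\subset\mathbb R^N$$
agree with the unit ball outside the ball $O$ of radius $2\sqrt\varepsilon$ around $-v_0$. As a family of bumps they still represent $x$.

Let $u=(q,t)$. For small $\varepsilon$, the balls $A(v)O$ with $(v,y)\in\iota^{-1}(q)$ are pairwise disjoint, by Observation 4.2 and the bound $|v-v'|\geq c_0$. Define $K_u\subset\mathbb R^N$ to agree with $A(v)\hat\Omega_{(y,t)}$ in each of these balls and with the unit ball elsewhere. A preimage can appear or disappear only where its bump is trivial. Hence $K_u$ is a smooth family of balls, constant outside a compact set.

*Proof of Proposition 4.1(2).* Consider the height function $1+\langle e,\cdot\rangle$ and the points of $\partial K_u$ where the inward normal is $e$. Outside the balls $A(v)O$, the only possible such point is $-e$, which has height $0$.

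Inside $A(v)O$, apply $A(v)^{-1}$. The height becomes $1+\langle v,w\rangle$, and we look for points of $\partial\hat\Omega_b$ with inward normal $(v,0)$. These are the points $(w,0)$ such that $w\in\partial\Omega_b$ has inward normal $v$. The equation is regular, because $v$ is part of a local coordinate system on the base and the dependence on $w'$ is non-degenerate. The $1$-jet of the critical value is (4.1). So, for fixed $t$, these critical points trace out exactly $\theta^a_t(Z)$.

To move them to the interior, add $\kappa(d)$ to the height. Here $d$ is the distance to $\partial K_u$, and $\kappa$ vanishes for $d\ge d_1$, is strictly convex on $(0,d_1)$ and tends to $+\infty$ at $0$. For small $d_1$, the critical points of the sum are the previous ones pushed inward by the distance $d_0$ at which $\kappa'=-1$. All critical values change by the constant $d_0+\kappa(d_0)$, which we subtract. Now translate $K_u$ into $\{w_N>0\}$, and adjoin the lower half-space with the function $-\log(-w_N)$. This gives a generating function for the trace of $\theta^a_t(Z)$, on a bundle of tubes of index zero.

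It remains to identify this bundle. Its definition uses only the injectivity of $v\mapsto A(v)v_0$ on pairs with $|v-v'|\geq c_0$. Since $A$ is null-homotopic and $N-1>2m+1$, general position gives a homotopy, through maps with this property, from $A$ to a map with values near the identity. For small $\varepsilon$ this deforms the bundle to one whose bumps all lie in a single chart of the unit sphere. Their frames are then close to the frame of the chart and can be straightened.

The classifying map is now a composite
$$S^n\longrightarrow C(\mathbb R^{N-1};S^4)\longrightarrow\mathcal H\xrightarrow{\ i\ }\mathcal T,$$
where $C$ denotes the space of finite configurations with labels in $S^4=(D\times(0,1))^+$. The first arrow records the preimages of $q$, with labels $(y,t)$. Under the equivalence $C(\mathbb R^\infty;S^4)\simeq\Omega^\infty\Sigma^\infty S^4$, it is the Pontryagin–Thom class of $S^m$ with the framing given by $\iota$ [KS78]. The second arrow places the corresponding bumps side by side, so it is the infinite loop extension of $x\colon S^4\to\mathcal H$ [May72].

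The composite is therefore $0$ for $a=0$ and $\pm i_*(x\cdot J\gamma)$ for $a=1$. Concatenating the two families finishes the proof. □

## 5. Proof of the main theorem

*Proof of Theorem 1.1.* Set $m=4j-1$. Let $\gamma$ generate $\pi_mO\cong\mathbb Z$, and let $x\in\pi_4\mathcal H$ be the class given by Proposition A.1. Proposition 4.1 provides an admissible isotopy $\varphi_t$. By Lemma 2.2,
$$\psi=h\,\varphi_1^{2^r}h^{-1}$$
is formally trivial for some $r$.

Suppose that $\psi_Q^l$ is symplectically pseudo-isotopic to the lift of a diffeomorphism of $Q$, and let $\hat f$ be the cotangent lift of this diffeomorphism. Apply Proposition 2.1 to the $2^rl$-th iterate of $\varphi_t$, and extend the resulting map $\Psi$ by the identity to $T^*Q$. The Lagrangian $L=\Psi(Q)$ has a lift that is Legendrian isotopic to the trace $\Gamma$ of this iterate, extended by the zero section. By Proposition 4.1, $\Gamma$ has a generating function on the tube bundle classified by $i\circ a\circ c$, where
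$$a=\pm2^rl\,x\cdot J\gamma\in\pi_n\mathcal H$$
and $c\colon Q\to S^n$ collapses the complement of the chart.

Let $F$ be a symplectic pseudo-isotopy that agrees with $\Psi\hat f^{-1}$ at infinity. After conjugating $F$ by a large dilation, we may assume that it is the identity on a disk bundle containing $L$. It then extends to all of $T^*Q$. The symplectomorphism
$$\phi=F^{-1}\Psi\hat f^{-1}$$
has compact support and sends the zero section to $L$. As $n$ is odd, $Q$ has zero Euler characteristic. So Theorem 3.4 shows that the tube bundle $i\circ a\circ c$ is rigid.

By Theorem 3.1(3), there is a map $\eta\colon Q\to G/O$ with $hw\circ\eta\simeq a\circ c$. Since $Q$ is stably parallelizable, $c$ has a stable right inverse $\sigma$. By Theorem 3.1(4), $hw$ is induced by a map of cohomology theories, so it commutes with $\sigma^*$. Therefore
$$a=\sigma^*c^*a=hw_*(\sigma^*\eta)$$
lies in the image of $\pi_n(G/O)$. Proposition A.1 now shows that $3^{\nu-1}$ divides $2^rl$, and hence divides $l$. Since $\nu\geq2$, this excludes $l=1$. □

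## Appendix A. A product in the Whitehead spectrum

**Proposition A.1.** *There is a class $x\in\pi_4\mathcal H$ with the following property. Let $n=4j+3$, let $\gamma$ generate $\pi_{4j-1}O$, and let $3^\nu$ be the largest power of $3$ dividing $j$, with $\nu\geq1$. If $l\,x\cdot J\gamma$ lies in $hw_*\pi_n(G/O)$, then $3^{\nu-1}$ divides $l$.*

We use three known results at the prime $3$.

- After $3$-completion, the cyclotomic trace of [BHM93] gives a map of spectra $\mathrm{Wh}\to\Sigma\mathbb{CP}^\infty_{-1}$. Its fiber is $\mathbf j\vee\Sigma^{-2}ko$, where $\mathbf j$ is the connective image-of-$J$ spectrum [Rog03]. The Lichtenbaum–Quillen conjecture assumed in [Rog03] has since been proved by Voevodsky and Rost.
- There is a $3$-local splitting $G/O\simeq BSO\times\mathrm{Cok}\,J$ [MM79]. The space $\mathrm{Cok}\,J$ has finite homotopy groups and trivial reduced $K$-theory [HS78].
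- The complex $e$-invariant of $J\gamma$ has order $3^{\nu+1}$ in $\mathbb Q/\mathbb Z_{(3)}$ [Ada66].

*Proof of Proposition A.1.* Let $P$ be the $3$-local suspension spectrum of $\mathbb{CP}^\infty$. Composing the trace with the collapse of the two bottom cells gives a map of spectra $T\colon\Sigma^{-1}\mathrm{Wh}\to P^\wedge_3$.

We first check that $T$ is an isomorphism on $\pi_4$ after completion. The spectrum $\mathbf j\vee\Sigma^{-2}ko$ has no homotopy in degrees $4$ and $5$. The fiber of the collapse is $3$-locally $S^{-2}\vee S^0$, with $\pi_4=0$ and $\pi_3=\mathbb Z/3$. The boundary map to this $\mathbb Z/3$ is detected by $\mathcal P^1\colon H^0\to H^4$ on $\mathbb{CP}^\infty_{-1}$. This operation vanishes, because $\mathcal P^1y^s=sy^{s+2}$ on the standard basis $y^s$, $s\geq-1$.

The group $\pi_4P=\mathbb Z_{(3)}$ is generated by a map $g$ of degree $2$ in homology. Choose $x$ such that $T_*x=ug$ for a $3$-adic unit $u$. Then
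$$T_*(l\,x\cdot J\gamma)=g\circ\theta,\qquad\text{where }\theta=lu\,J\gamma\in\pi^s_{4j-1}\otimes\mathbb Z_3 .$$
Since $n$ is odd, the group $\pi_nP$ is finite and is unchanged by completion.

Assume that $l\,x\cdot J\gamma$ comes from $\pi_n(G/O)$. The $3$-local group $\pi_nBSO$ vanishes, so $g\circ\theta$ factors through a map from $X=\Sigma^\infty\mathrm{Cok}\,J$ to $P^\wedge_3$. This map lifts to $P$, because $X$ is rationally trivial and the cofiber of $P\to P^\wedge_3$ is rational.

Let $C$ be the cone of $g\circ\theta$. It receives maps from $S^4\cup_\theta e^{n+1}$ and from $X\cup e^{n+1}$. Evaluation on the two top cells defines linear forms $s$ and $s'$ on $H^{n+1}(C;\mathbb Q)$. They agree on the image of $H^{n+1}(S^{n+1};\mathbb Q)$, so $s-s'$ factors through $H^{n+1}(\mathbb{CP}^\infty;\mathbb Q)$.

Let $\mathcal L$ be the Hopf bundle. For each integer $d$, the class $\mathcal L^d-1$ extends to a class $\zeta_d$ in the $3$-local $K$-theory of $C$, again because $n$ is odd. Its pullback under $g$ is $d^2$ times the Bott class, so
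$$s(\mathrm{ch}\,\zeta_d)\equiv d^2e(\theta)\pmod{\mathbb Z_{(3)}}.$$
On the other hand $s'(\mathrm{ch}\,\zeta_d)\in\mathbb Z_{(3)}$, since $X\cup e^{n+1}\to S^{n+1}$ is an isomorphism in $K$-theory and in rational cohomology. The component of $\mathrm{ch}\,\mathcal L^d$ in degree $n+1$ is $d^{2j+2}$ times that of $\mathrm{ch}\,\mathcal L$. Hence there is $\tau\in\mathbb Q$, independent of $d$, such that
$$d^2e(\theta)\equiv d^{2j+2}\,\tau\pmod{\mathbb Z_{(3)}}.$$
Taking $d=1$ gives $\tau\equiv e(\theta)$. Taking $d=3$ then gives $9(1-3^{2j})\,e(\theta)\equiv0$, so $9e(\theta)\equiv0$. Since $e(\theta)=lu\,e(J\gamma)$, it follows that $3^{\nu+1}$ divides $9l$. □
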